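\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{restateA}{Theorem~\ref{thm:main}}
\newtheorem*{restateB}{Theorem~\ref{thm:seese}}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\pw{\operatorname{pw}}
\newcommand\cl{\operatorname{cl}}
\newcommand\cN{\mathcal N}
\newcommand\cM{\mathcal M}

\begin{document}
\title{Matroids of bounded path-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a tree $T$, let $T^+$ be obtained by adding a vertex adjacent to all vertices of $T$. We prove that every matroid of sufficiently large path-width has large branch-width or has $M(T^+)$ or its dual as a minor. No representation is assumed. This yields the analogue of the excluded-forest theorem of Robertson and Seymour for matroids over every finite field. For large branch-width, we show that uniform matroids are the only obstacle to the matroid form of Seese's conjecture: a class of matroids with decidable monadic second-order theory has bounded branch-width or has every uniform matroid as a minor. Consequently, a class that excludes a uniform minor and has unbounded branch-depth, path-width, or branch-width transduces all paths, all trees, or all graphs, respectively.
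\end{abstract}

\section{Introduction}

\emph{Path-width} measures how well a structure can be cut along a line. Robertson and Seymour~\cite{RS83} proved that a minor-closed class of graphs has bounded path-width exactly when it omits a forest. This is the middle one of three obstruction theorems: paths are the obstructions for tree-depth, trees for path-width, and grids for tree-width.

The same programme has been carried out for the cut-rank function of a graph. Kwon and Oum~\cite{KO} found the vertex-minor obstructions for depth-$2$ rank-brittleness, aiming at the conjecture that paths are the obstructions for rank-depth. Kwon, McCarty, Oum, and Wollan~\cite{KMOW} proved that conjecture, using the grid theorem for vertex-minors~\cite{GKMW}. Boja\'nczyk and Ohlmann~\cite{BO} found the unavoidable induced subgraphs of graphs with bounded clique-width and large linear clique-width. Very recently, trees were shown to be the vertex-minor obstructions for linear rank-width~\cite{Forest}.

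The cut-rank function of a bipartite graph is the connectivity function of a binary matroid, and the three parameters make sense for all matroids, where they are called branch-depth~\cite{DKO}, path-width~\cite{Kashyap}, and branch-width. Much less is known in this generality. Across a cut of bounded rank in a graph there are boundedly many neighborhoods, and this allows pigeonhole arguments such as the search for twins in~\cite{KMOW}. A matroid has no such finiteness, as a long line already shows.

For branch-depth, Gollin, Hendrey, Mayhew, and Oum~\cite{GHMO} proved that a matroid of large branch-depth has a large fan minor or large branch-width. For branch-width, we have the following conjecture.

\begin{conjecture}[Johnson, Robertson, and Seymour; see~\cite{GGW}]\label{conj:grid}
For every $n$, every matroid of sufficiently large branch-width has a minor isomorphic to $U_{n,2n}$, to the cycle matroid of the $n\times n$ grid, or to the bicircular matroid of that grid or its dual.
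\end{conjecture}

Geelen, Gerards, and Whittle~\cite{GGW} proved it for matroids with no long line as a minor of the matroid or its dual.

We determine the obstructions for path-width up to branch-width. For a tree $T$, let $T^+$ be the graph obtained from $T$ by adding a new vertex, the \emph{apex}, adjacent to all others. Our first theorem is the following.

\begin{theorem}\label{thm:main}
For every tree $T$ and every integer $w$, there is an integer $K$ such that every matroid of branch-width at most $w$ and path-width at least $K$ has a minor isomorphic to $M(T^+)$ or $M(T^+)^*$.
\end{theorem}

Together with~\cite{GGW}, this gives an excluded-forest theorem over every finite field.

\begin{corollary}\label{cor:field}
Let $q\ge 2$, and let $\cM$ be a minor-closed class of matroids containing neither $U_{2,q+2}$ nor $U_{q,q+2}$; for instance, a minor-closed class of $\mathrm{GF}(q)$-representable matroids. Then $\cM$ has bounded path-width if and only if there is a tree $T$ such that neither $M(T^+)$ nor $M(T^+)^*$ is in $\cM$.
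\end{corollary}

The two families correspond to the apex-forests and the outerplanar graphs, which are the unavoidable minors of $2$-connected graphs of large path-width~\cite{DT,HJMW}.

If Conjecture~\ref{conj:grid} holds, then Theorem~\ref{thm:main} should leave uniform matroids as the only further obstructions for path-width. We do not prove Conjecture~\ref{conj:grid}. We do prove, for all matroids, the logical statement for which grid theorems are commonly used.

Seese~\cite{Seese} conjectured that a class of structures with decidable monadic second-order (MSO) theory is tree-like. Courcelle and Oum~\cite{CO} proved this for graphs in the presence of a parity predicate, and Hlin\v{e}n\'y and Seese~\cite{HS} proved it for matroids over a fixed finite field. Both proofs rest on~\cite{GGW}. Our second theorem uses neither a field nor a grid theorem. Transductions are defined in Section~\ref{sec:logic}.

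\begin{theorem}\label{thm:seese}
Let $n$ be a positive integer, and let $\cM$ be a class of matroids with no $U_{n,2n}$-minor. If $\cM$ has unbounded branch-width, then $\cM$ transduces all graphs, and its MSO theory is undecidable.
\end{theorem}

The exception is necessary, because the class of uniform matroids has unbounded branch-width and a decidable MSO theory. The two theorems and~\cite{GHMO} give logical obstructions at all three levels.

\begin{corollary}\label{cor:three}
Let $n$ be a positive integer, and let $\cM$ be a class of matroids with no $U_{n,2n}$-minor. If $\cM$ has unbounded branch-depth, path-width, or branch-width, then it transduces all paths, all trees, or all graphs, respectively.
\end{corollary}

Let us outline the proof of Theorem~\ref{thm:main}. We work with \emph{wide} sets, which have large path-width and are attached to the rest of the matroid by a separation of small order. Section~\ref{sec:wide} shows how to find them. The main difficulty is an element spanned by every wide set. In Section~\ref{sec:reduce}, we show that contracting such elements lowers an invariant of the class. We can therefore pass to a subclass in which wide sets can be made skew to any set disjoint from them. This step replaces the pigeonhole arguments used for graphs. In Section~\ref{sec:circuit}, we show that in this subclass two given elements lie on a circuit that misses a wide set. Otherwise the wide sets would be arranged along a line, and the path-width would be small. Section~\ref{sec:main} assembles the tree from $2$-sums. Section~\ref{sec:logic} proves Theorem~\ref{thm:seese} and Corollary~\ref{cor:three}.

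\section{Preliminaries}\label{sec:prelim}

All matroids are finite, and classes are closed under isomorphism. We follow Oxley~\cite{Oxley} for terminology and basic facts. The ground set of a matroid $M$ is denoted by $E(M)$, or by $E$ if $M$ is clear. A set $X\subseteq E$ is \emph{connected} if $M|X$ is connected. For a basis $F$, the \emph{fundamental graph} is the bipartite graph on $E$ in which $a\in F$ is adjacent to $b\notin F$ when $a$ lies in the unique circuit contained in $F\cup\{b\}$.

\subsection{Connectivity}

The \emph{connectivity function} of $M$ is
\[
\lambda_M(X)=r(X)+r(E-X)-r(E)=r(X)+r^*(X)-\abs X .
\]
It is symmetric, submodular, and invariant under duality. In particular, each of $\lambda(X\cup Y)$, $\lambda(X\cap Y)$, and $\lambda(X-Y)$ is at most $\lambda(X)+\lambda(Y)$. If $N$ is a minor of $M$, then $\lambda_N(X\cap E(N))\le\lambda_M(X)$.

For disjoint sets $X$ and $Y$, let
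\[\sqcap_M(X,Y)=r(X)+r(Y)-r(X\cup Y).\]
This is non-decreasing in both arguments, and so it is at most $\lambda_M(X)$. The sets are \emph{skew} if $\sqcap_M(X,Y)=0$, and \emph{coskew} if $\sqcap_{M^*}(X,Y)=0$.

\begin{lemma}\label{lem:minor}
Let $N=M/C\setminus D$ and $Z\subseteq X\subseteq E(N)$. Then
\[
\lambda_M(Z)-\lambda_N(Z)=\sqcap_M(Z,C)+\sqcap_{M^*}(Z,D)\le\lambda_M(X).
\]
\end{lemma}
\begin{proof}
We have $r_N(Z)=r_M(Z)-\sqcap_M(Z,C)$, and dually $r_{N^*}(Z)=r_{M^*}(Z)-\sqcap_{M^*}(Z,D)$. This gives the equality. The middle expression is non-decreasing in $Z$, and so it is at most $\lambda_M(X)-\lambda_N(X)$.
\end{proof}

\subsection{Path-width and branch-width}

For $X\subseteq E$, let $\omega_M(X)$ be the least $k$ such that $X$ has an ordering in which every initial segment $Z$ satisfies $\lambda_M(Z)\le k$. The \emph{path-width} of $M$ is $\pw(M)=\omega_M(E)$. It equals the largest path-width of a component of $M$.

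\begin{lemma}\label{lem:omega}
Let $X\subseteq E(M)$, and let $N$ be a minor of $M$.
\begin{enumerate}[(1)]
\item If $(X_1,\ldots,X_m)$ is a partition of $X$ and $\lambda_M(X_1\cup\cdots\cup X_i)\le c$ for all $i$, then $\omega_M(X)\le c+\max_i\omega_M(X_i)$.
\item $\omega_N(X\cap E(N))\le\omega_M(X)$.
\item If $X\subseteq E(N)$, then $\pw(N)\ge\omega_M(X)-\lambda_M(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), concatenate optimal orderings of the parts. For (2), restrict an optimal ordering of $X$. For (3), note that $\pw(N)\ge\pw(N|X)$ by (2), and apply Lemma~\ref{lem:minor} to the initial segments of an optimal ordering for $N|X$.
\end{proof}

A \emph{decomposition} of $M$ is a rooted tree whose leaves are the elements of $M$ and whose other nodes have two children each. The set of leaves below a node is \emph{displayed}. Any two displayed sets are nested or disjoint. The \emph{width} of the decomposition is the maximum of $\lambda_M$ over the displayed sets, and the \emph{branch-width} of $M$ is the least width of a decomposition. (Some authors add $1$.)

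A decomposition of $M$ is also one of $M^*$. It induces a decomposition of every non-empty minor $N$, whose displayed sets are the non-empty sets $D\cap E(N)$ with $D$ displayed.

\begin{theorem}[Geelen, Gerards, and Whittle~\cite{GGW}]\label{thm:ggw}
For all $q\ge2$ and $n$, every matroid of sufficiently large branch-width has a minor isomorphic to $U_{2,q+2}$, $U_{q,q+2}$, or the cycle matroid of the $n\times n$ grid.
\end{theorem}

\subsection{Two-sums}

We use the following standard facts; see~\cite[Sections 4.3, 7.1, and 8.3]{Oxley}.

If $e$ is an element of a connected matroid $M$, then $M\setminus e$ or $M/e$ is connected. Hence $M$ has a connected minor on every non-empty subset of $E$. On two elements, this minor is $U_{1,2}$. On three elements, it is $U_{1,3}$ or $U_{2,3}$.

Suppose that $M$ is connected and $(P,Q)$ is a partition of $E$ with $\lambda(P)=1$ and $\abs P,\abs Q\ge2$. Then $M$ is a $2$-sum $M_1\oplus_2M_2$ of connected matroids on $P\cup\{p\}$ and $Q\cup\{p\}$, where $p$ is a new element, the \emph{basepoint}. Both summands are isomorphic to minors of $M$, and $M_1\setminus p=M|P$ and $M_2\setminus p=M|Q$.

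The $2$-sum commutes with duality. If a summand is replaced by a connected minor that contains the basepoint and at least one other element, then the result is a minor of the original sum. We allow $U_{1,2}$ as a summand; it only renames the basepoint.

\begin{lemma}\label{lem:twosum}
Let $P$ and $Q$ be skew connected sets in a connected matroid $M$, each of size at least $2$. Then $M$ has a minor $M_1\oplus_2M_2$ with basepoint $p$ such that $M_1$ and $M_2$ are connected, $M_1\setminus p=M|P$, and $M_2\setminus p=M|Q$.
\end{lemma}
\begin{proof}
Some circuit meets both $P$ and $Q$. After we contract its elements outside $P\cup Q$, the sets $P$ and $Q$ are not skew. So there is a minimal set $Z\subseteq E-(P\cup Q)$ with $\sqcap_{M/Z}(P,Q)>0$, and $Z\ne\emptyset$.

Contracting one element $z$ raises $\sqcap(P,Q)$ by at most $1$, and raises it only if $z$ is spanned by neither $P$ nor $Q$. Apply this to $M/(Z-\{z\})$ for each $z\in Z$. We find that $\sqcap_{M/Z}(P,Q)=1$ and that $Z$ is independent in both $M/P$ and $M/Q$. Thus $N=(M/Z)|(P\cup Q)$ satisfies $N|P=M|P$, $N|Q=M|Q$, and $\lambda_N(P)=1$. It follows that $N$ is connected and is the required $2$-sum.
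\end{proof}

\section{Lemmas on wide sets}\label{sec:wide}

From here until the end of Section~\ref{sec:main}, we fix a positive integer $w$. For $k\ge2$, a set $X$ in a matroid is \emph{$k$-wide} if
\[\lambda(X)\le w\quad\text{and}\quad\omega(X)\ge k.\]
This notion is invariant under duality. A $k$-wide set has at least two elements.

\begin{lemma}\label{lem:two}
Fix a decomposition of $M$ of width at most $w$. Let $k\ge2$, let $D$ be displayed, and let $Z$ be a set with $\lambda(Z)\le c$. If $\omega(D\cap Z)\ge k+c+w$, then $D$ contains two disjoint displayed sets $D'$ and $D''$ such that $\omega(D'\cap Z)\ge k$ and $\omega(D''\cap Z)\ge k$.
\end{lemma}
\begin{proof}
Suppose not. Then the displayed sets $D'\subseteq D$ with $\omega(D'\cap Z)\ge k$ are nested. So they all belong to a maximal chain $D_0\subset D_1\subset\cdots\subset D_m=D$ of displayed subsets of $D$. The set $D_0$ has one element, and each $D_i-D_{i-1}$ is a displayed set outside the chain. Hence each of these sets meets $Z$ in a set with $\omega<k$. Since $\lambda(D_i\cap Z)\le c+w$ for all $i$, Lemma~\ref{lem:omega}(1) gives $\omega(D\cap Z)<k+c+w$, a contradiction.
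\end{proof}

With $Z=E$, repeated use of this lemma shows that a matroid of branch-width at most $w$ and path-width at least $k+iw$ has $2^i$ disjoint $k$-wide sets.

\begin{lemma}\label{lem:shrink}
For all $c\ge1$ and $k\ge2$, there is an integer $g(c,k)$ with the following property. In a matroid of branch-width at most $w$, every set $Z$ with $\lambda(Z)\le c$ and $\omega(Z)\ge g(c,k)$ has a proper subset that is connected and $k$-wide.
\end{lemma}
\begin{proof}
Let $g(c,k)=k+w+c(c+w)$. Repeated use of Lemma~\ref{lem:two} gives disjoint displayed sets $D_1,\ldots,D_{c+1}$ with $\omega(D_i\cap Z)\ge k+w$. If $\lambda(Z\cup D_i)<\lambda(Z)$ for all $i$, then submodularity gives
\[\lambda(Z\cup D_1\cup\cdots\cup D_{c+1})\le\lambda(Z)-(c+1)<0,\]
which is impossible. So $\lambda(Z\cup D_i)\ge\lambda(Z)$ for some $i$. By submodularity again, $X=Z\cap D_i$ satisfies $\lambda(X)\le\lambda(D_i)\le w$. Also $X\ne Z$, because $Z$ meets the other sets $D_j$.

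By Lemma~\ref{lem:minor}, every union of components of $M|X$ has $\lambda_M\le w$. By Lemma~\ref{lem:omega}(1), some component $Y$ of $M|X$ has $\omega_M(Y)\ge k$.
\end{proof}

\section{Reducing the class}\label{sec:reduce}

A class of matroids is \emph{admissible} if it is closed under minors and duality, its members have branch-width at most $w$, and it has unbounded path-width.

A \emph{$(j,k)$-decomposition} of $M$ is a decomposition of width at most $w$ in which every displayed set $D$ with $\omega_M(D)\ge k$ satisfies $\lambda_M(D)\le j$. By Lemma~\ref{lem:omega}(2), having a $(j,k)$-decomposition is preserved by minors and by duality. The \emph{order} of an admissible class is the least integer $j$ such that, for some $k$, every non-empty member has a $(j,k)$-decomposition. The order is at most $w$. It is non-negative, because the ground set is displayed.

An admissible class is \emph{reduced} if it has no admissible subclass of smaller order. Every admissible class has a reduced subclass. We now fix a reduced class $\cN$. In Sections~\ref{sec:reduce}--\ref{sec:main}, all bounds may depend on $w$ and $\cN$, but never on the individual matroid.

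\begin{lemma}\label{lem:element}
For every $k\ge2$, there is $K$ such that if $M\in\cN$ has path-width at least $K$ and $e$ is a non-loop element of $M$, then some $k$-wide set does not span $e$.
\end{lemma}
\begin{proof}
Let $j$ be the order of $\cN$. Choose $k_0\ge k$ so that every non-empty member of $\cN$ has a $(j,k_0)$-decomposition. Suppose that there are matroids $M\in\cN$ of arbitrarily large path-width, each with a non-loop $e$ spanned by all $k$-wide sets.

Take such an $M$ and a $(j,k_0)$-decomposition of it. By Lemma~\ref{lem:two}, there is a displayed set $X$ with $e\notin X$ and $\omega_M(X)\ge\pw(M)-w$. Let $N=(M/e)|X$. By Lemma~\ref{lem:omega}(3), $\pw(N)\ge\pw(M)-2w$.

Let $D\subseteq X$ be a displayed set with $\omega_N(D)\ge k_0$. Then $\omega_M(D)\ge k_0$. So $\lambda_M(D)\le j$, and $D$ spans $e$ in $M$. By Lemma~\ref{lem:minor},
\[\lambda_N(D)\le\lambda_M(D)-\sqcap_M(D,\{e\})\le j-1.\]
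Thus $N$ has a $(j-1,k_0)$-decomposition. The minors of these matroids $N$ and of their duals form an admissible subclass of order less than $j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:skew}
For every $k\ge2$, there is $K$ with the following property. Let $M\in\cN$, let $X$ be a $K$-wide set, and let $F\subseteq E-X$. Then $X$ has a connected $k$-wide subset that is both skew and coskew to $F$.
\end{proposition}
\begin{proof}
We first claim that, for every $k'\ge 2$, if $X$ is sufficiently wide and $\sqcap(F,X)>0$, then $X$ has a $k'$-wide subset $X'$ with $\sqcap(F,X')<\sqcap(F,X)$.

Let $I$ be a basis of $F$ in $M/X$. Then $\abs I=r(F)-\sqcap(F,X)<r(F)$, so there is an element $e\in F-\cl_M(I)$. Let
\[N=(M/I)|(X\cup\{e\}).\]
Then $e$ is not a loop of $N$, and $\pw(N)\ge\omega_M(X)-w$. By Lemma~\ref{lem:element}, $N$ has a $g(2w,k')$-wide set $Z$ that does not span $e$ in $N$. In particular, $Z\subseteq X$.

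The set $I$ is independent in $M/Z$, and $e\notin\cl_M(Z\cup I)$. So $I\cup\{e\}$ is independent in $M/Z$, and
\[\sqcap_M(F,Z)\le r(F)-\abs I-1<\sqcap_M(F,X).\]
Moreover, $\lambda_M(Z)\le2w$ by Lemma~\ref{lem:minor}, and $\omega_M(Z)\ge\omega_N(Z)$. By Lemma~\ref{lem:shrink}, $Z$ contains a set $X'$ that is $k'$-wide in $M$. This proves the claim.

Initially $\sqcap(F,X)\le w$. So at most $w$ applications of the claim give a subset of $X$ that is skew to $F$. At most $w$ further applications, now in $M^*\in\cN$, make it coskew to $F$ as well. If $K$ is large enough, the resulting set is $g(w,k)$-wide, and Lemma~\ref{lem:shrink} gives a connected $k$-wide subset of it.
\end{proof}

\section{A circuit missing a wide set}\label{sec:circuit}

The next proof uses a familiar principle from the study of path-width of graphs, for example in~\cite{GJNW}: if every heavy part separates two terminals, then the heavy parts are linearly arranged. In a matroid this can fail, since deleting many different sets may cut off the same component. Proposition~\ref{prop:skew} lets us avoid that situation.

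\begin{proposition}\label{prop:circuit}
For every $k\ge2$, there is $K$ with the following property. Let $M\in\cN$ be connected, let $X$ be a $K$-wide set, and let $x$ and $y$ be distinct elements outside $X$. Then some circuit containing $x$ and $y$ is disjoint from a $k$-wide subset of $X$.
\end{proposition}
\begin{proof}
Suppose that there is no such circuit. We will bound $\omega(X)$ in terms of $k$.

A \emph{piece} is an inclusion-wise minimal connected $k$-wide subset of $X$. By Lemma~\ref{lem:shrink}, every piece $Y$ has $\omega(Y)<g(w,k)$. For a piece $Y$, let $F(Y)$ and $G(Y)$ be the components of $M\setminus Y$ containing $x$ and $y$, respectively. By assumption, they are distinct. By Lemma~\ref{lem:minor},
\[\lambda_M(F(Y))\le\lambda_M(E-Y)\le w.\]

We claim the following.
\begin{quote}
$(*)$ If $Y$ and $Y'$ are disjoint pieces, and $Y$ is disjoint from and coskew to $F(Y')$, then $F(Y')\cup Y'\subseteq F(Y)$. The same holds with $G$ in place of $F$.
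\end{quote}
The set $F(Y')$ is connected, contains $x$, and misses $Y$. So $F(Y')\subseteq F(Y)$. By Lemma~\ref{lem:minor} and the connectivity of $M$,
\[\lambda_{M\setminus Y}(F(Y'))=\lambda_M(F(Y'))>0,\]
and so the inclusion is strict. Since $F(Y')$ is a component of $M\setminus Y'$, the larger connected set $F(Y)$ meets $Y'$. As $Y'$ is connected and misses $Y$, we obtain $Y'\subseteq F(Y)$. The argument for $G$ is the same. This proves $(*)$.

Choose a longest sequence $Y_1,\ldots,Y_m$ of pieces, possibly empty, such that
\[F(Y_i)\cup Y_i\subseteq F(Y_{i+1})\qquad\text{for }1\le i<m.\]
For $1\le i\le m$, write $F_i=F(Y_i)$ and $L_i=F_i\cup Y_i$. Let $L_0=\emptyset$ and $F_{m+1}=E$. For $0\le i\le m$, let
\[R_i=(F_{i+1}-L_i)\cap X .\]
Then $\lambda(L_i)\le2w$ and $\lambda(R_i)\le4w$.

We show that $\omega(R_i)<K'$ for a constant $K'$ depending only on $k$. Suppose that $\omega(R_i)$ is sufficiently large. By Lemma~\ref{lem:shrink}, $R_i$ contains a set as wide as we wish. Note that $R_i$ misses $F_i$ if $i\ge1$, and misses $G(Y_{i+1})$ if $i<m$. Applying Proposition~\ref{prop:skew} at most twice, we find a piece $Y\subseteq R_i$ that is coskew to $F_i$ if $i\ge1$, and to $G(Y_{i+1})$ if $i<m$.

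If $i\ge1$, then $Y$ misses $Y_i$, and $(*)$ gives $F_i\cup Y_i\subseteq F(Y)$. If $i<m$, then $Y$ misses $Y_{i+1}$, and $(*)$ gives $Y_{i+1}\subseteq G(Y)$. In that case $F(Y)$ misses $Y_{i+1}$, and therefore $F(Y)\cup Y\subseteq F_{i+1}$. So $Y$ can be inserted into the sequence after its first $i$ terms. This contradicts the choice of the sequence.

Finally, $(R_0,Y_1,R_1,\ldots,Y_m,R_m)$ is a partition of $X$. Each union of an initial segment of its parts has the form $F_i\cap X$ or $L_i\cap X$, and so has $\lambda\le3w$. By Lemma~\ref{lem:omega}(1),
\[\omega(X)<3w+\max\{K',g(w,k)\}.\]
We take $K$ to be the right-hand side.
\end{proof}

\section{Main proof}\label{sec:main}

We can now prove the first theorem, which we recall.

\begin{restateA}
For every tree $T$ and every integer $w$, there is an integer $K$ such that every matroid of branch-width at most $w$ and path-width at least $K$ has a minor isomorphic to $M(T^+)$ or $M(T^+)^*$.
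\end{restateA}

The following lemma provides the steps from which the tree is built. In its statement, $M_1$ and $M_2$ denote connected members of $\cN$ of path-width at least $k$, attached at the basepoints $p_1$ and $p_2$.

\begin{lemma}\label{lem:step}
For every $k\ge2$, there is $K$ such that the following hold for every connected $M\in\cN$ with $\pw(M)\ge K$ and every $e\in E$.
\begin{enumerate}[(1)]
\item For every $f\in E-\{e\}$, $M$ has a minor $R\oplus_2M_1$, where $R$ is a connected matroid on $\{e,f,p_1\}$.
\item For each $R_0\in\{U_{1,3},U_{2,3}\}$, $M$ has a minor $R\oplus_2M_1$, where $R\cong R_0$ and $e\in E(R)$.
\item $M$ has a minor $M_1\oplus_2R\oplus_2M_2$, where $R$ is a connected matroid on $\{e,p_1,p_2\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\in E-\{e\}$. By Lemma~\ref{lem:two}, some sufficiently wide set misses $e$ and $f$. By Propositions~\ref{prop:circuit} and~\ref{prop:skew}, there are a circuit $C$ containing $e$ and $f$ and a connected $(k+w)$-wide set $Y$ skew to $C$. By Lemma~\ref{lem:twosum}, $M$ has a minor $M_0\oplus_2M_1$ with connected summands such that $M_0\setminus p_1=M|C$ and $M_1\setminus p_1=M|Y$. By Lemma~\ref{lem:omega}, $\pw(M_1)\ge\pw(M|Y)\ge k$.

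To prove (1), replace $M_0$ by a connected minor on $\{e,f,p_1\}$.

To prove (2), note that $p_1$ is neither a loop nor a coloop of $M_0$. So $C-\{e\}$ is a basis of $M_0$, and the fundamental circuit of $p_1$ contains some $f'\in C-\{e\}$. Then $M_0/(C-\{e,f'\})$ is a loopless matroid of rank $1$ on $\{e,f',p_1\}$. This gives the case $R_0=U_{1,3}$. Applying that case to $M^*$ gives the case $R_0=U_{2,3}$.

To prove (3), use Lemmas~\ref{lem:two} and~\ref{lem:shrink} to choose disjoint, sufficiently wide sets $X_1$ and $X_2$ that miss $e$, with $X_1$ connected. Let $y\in X_1$. By Proposition~\ref{prop:circuit}, some circuit $C'$ containing $e$ and $y$ misses a sufficiently wide subset of $X_2$. The set $P=C'\cup X_1$ is connected. By Proposition~\ref{prop:skew}, there is a connected $(k+w)$-wide set $Q$ skew to $P$.

By Lemma~\ref{lem:twosum}, $M$ has a minor $M'\oplus_2M_2$ with connected summands such that $M'\setminus p_2=M|P$ and $M_2\setminus p_2=M|Q$. We have $\pw(M_2)\ge k$ and $\pw(M')\ge\omega_M(X_1)-w$. Now apply (1) to $M'$ with the elements $e$ and $p_2$.
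\end{proof}

Let $T_h$ be the complete binary tree of height $h$, where $T_0$ has one vertex. Add to $T_h^+$ a second edge between the root and the apex. Let $A_h$ be the cycle matroid of the resulting graph, and call the added edge the \emph{handle} of $A_h$ and of $A_h^*$.

Then $A_0\cong A_0^*\cong U_{1,2}$. For $h\ge1$, the matroid $A_h$ is obtained as follows. Start with $U_{1,4}$ on $\{e,f,p_1,p_2\}$, where $e$ is the handle. For $i=1,2$, take the $2$-sum at $p_i$ with a copy of $U_{2,3}$ on $\{p_i,g_i,q_i\}$. Call the resulting matroid $S$. Then take the $2$-sum at each $q_i$ with a copy of $A_{h-1}$ whose handle is $q_i$. Here $g_1$ and $g_2$ are the two edges of $T_h$ at the root.

\begin{proposition}\label{prop:tree}
For all $a,b\ge0$, there is $K$ such that if $M\in\cN$ is connected, $\pw(M)\ge K$, and $e\in E$, then $M$ has a minor isomorphic to $A_a$ or $A_b^*$ with handle $e$.
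\end{proposition}
\begin{proof}
We use induction on $a+b$. If $a=0$ or $b=0$, take a connected minor on $e$ and one other element. So let $a,b\ge1$.

Apply Lemma~\ref{lem:step}(3) with a sufficiently large $k$. By passing to $M^*$ and exchanging $a$ and $b$ if necessary, we may assume that $R\cong U_{1,3}$. Apply Lemma~\ref{lem:step}(2) with $R_0=U_{1,3}$ to $M_1$ and its basepoint. The $2$-sum of two copies of $U_{1,3}$ is $U_{1,4}$. So we obtain a minor consisting of a copy of $U_{1,4}$ that contains $e$, with two connected summands of large path-width attached. Next apply Lemma~\ref{lem:step}(2) with $R_0=U_{2,3}$ to each of these summands and its basepoint.

We obtain a minor $N_1\oplus_2S\oplus_2N_2$ of $M$, where $N_i\in\cN$ is connected, has sufficiently large path-width, and is attached at $q_i$. By induction, each $N_i$ has a minor isomorphic to $A_{a-1}$ or $A_b^*$ with handle $q_i$.

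If both have $A_{a-1}$, then $M$ has $A_a$ with handle $e$. Otherwise, we may assume that $N_1$ has $A_b^*$. The connected matroid $S\oplus_2N_2$ has $U_{1,2}$ as a minor on $\{e,q_1\}$. So $M$ has $A_b^*$ with handle $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $w\ge1$. Consider the class of matroids of branch-width at most $w$ with no minor isomorphic to $M(T^+)$ or $M(T^+)^*$. If the theorem fails, then this class is admissible. Let $\cN$ be a reduced subclass. It has connected members of arbitrarily large path-width.

Choose $h$ so that $T$ is a minor of $T_h$. Then $M(T^+)$ is a minor of $A_h$. Proposition~\ref{prop:tree} with $a=b=h$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:field}]
Suppose that $\cM$ omits $M(T^+)$ and its dual. The graph $T^+$ is planar, so it is a minor of a grid. By Theorem~\ref{thm:ggw}, $\cM$ has bounded branch-width. By Theorem~\ref{thm:main}, it has bounded path-width.

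For the converse, it suffices to show that the matroids $M(T^+)$ have unbounded path-width. The fundamental graph of $M(T^+)$ for the basis formed by the edges at the apex is the $1$-subdivision of $T$. The connectivity function of a binary matroid is the cut-rank function of a fundamental graph~\cite{Oum}. So $\pw(M(T^+))$ is the linear rank-width of the $1$-subdivision of $T$. The linear rank-width of a tree equals its path-width as a graph~\cite{AK}, which is unbounded on these subdivisions.
\end{proof}

\section{Branch-width and monadic second-order logic}\label{sec:logic}

An \emph{MSO formula} for matroids has variables for elements and for sets of elements. It uses equality, membership, and a predicate stating that a set is independent. The \emph{MSO theory} of a class is the set of sentences true in all its members. Bases, circuits, and fundamental graphs of a minor $M/C\setminus D$ can all be described by MSO formulas, given $C$ and $D$.

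A class $\cM$ \emph{transduces} a class $\mathcal G$ of graphs if there are MSO formulas $\nu(x,\bar Z)$ and $\eta(x,y,\bar Z)$ with the following property. For every $G\in\mathcal G$, there are $M\in\cM$ and a tuple $\bar Z$ of subsets of $E(M)$ for which $\nu$ defines the vertices and $\eta$ defines the edges of a graph isomorphic to $G$.

A set $W\subseteq E$ is \emph{well-linked} if $\lambda(Z)\ge\min\{\abs{W\cap Z},\abs{W-Z}\}$ for all $Z\subseteq E$. We use two known results.

\begin{theorem}[Oum and Seymour~\cite{OS}]\label{thm:welllinked}
For every $k$, every matroid of sufficiently large branch-width has a well-linked set of size $k$.
\end{theorem}

\begin{theorem}[Tutte's linking theorem; see~{\cite[Section 8.5]{Oxley}}]\label{thm:tutte}
For disjoint sets $A,B\subseteq E(M)$, there is a minor $N$ of $M$ on $A\cup B$ with
\[\lambda_N(A)=\min\{\lambda_M(Z):A\subseteq Z\subseteq E(M)-B\}.\]
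\end{theorem}

It is classical that a linear order together with a test for equal cardinality makes MSO undecidable; see~\cite{KR}. We will define both on a large well-linked set. The test comes directly from Tutte's theorem.

\begin{lemma}\label{lem:count}
Let $A$ and $B$ be disjoint subsets of a well-linked set in $M$. Then $\abs A=\abs B$ if and only if $M$ has a minor in which both $A$ and $B$ are bases.
\end{lemma}
\begin{proof}
Two bases of a matroid have the same size. Conversely, suppose that $\abs A=\abs B=m$. By Theorem~\ref{thm:tutte}, there is a minor $N$ on $A\cup B$ with $r_N(A)+r_N(B)-r(N)\ge m$. Both $r_N(A)$ and $r_N(B)$ are at most $\min\{m,r(N)\}$. So all three ranks equal $m$.
\end{proof}

The order will come from the next lemma, which is the only place where uniform minors are excluded. Its covering step is of the kind used by Geelen and Kabell~\cite{GK}.

\begin{lemma}\label{lem:triangular}
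For all $n\ge2$ and $s\ge0$, there is $m_s$ with the following property. Let $N$ be a matroid with no $U_{n,2n}$-minor, let $A$ be a basis, and let $B\subseteq E(N)-A$ be independent with $\abs B\ge m_s$. Then there are a basis $F$ and distinct elements $a_1,\ldots,a_s\in A\cap F$ and $b_1,\ldots,b_s\in B-F$ such that, in the fundamental graph for $F$, the element $a_i$ is adjacent to $b_i$ and is not adjacent to $b_j$ for any $j>i$.
\end{lemma}
\begin{proof}
Let $m_0=0$ and $m_s=4^n(m_{s-1}+n)$. We use induction on $s$, the case $s=0$ being trivial.

Extend $n$ elements of $B$ to a basis of $N$ by a set $A'\subseteq A$. Then $N/A'$ has rank $n$ and is spanned by $B$. Choose a maximal set $J\subse B$ with $\abs J\ge n$ such that every $n$-element subset of $J$ is a basis of $N/A'$. As there is no $U_{n,2n}$-minor, $\abs J<2n$. By maximality, every element of $B$ is spanned in $N/A'$ by $n-1$ elements of $J$. Hence there is $I\subseteq J$ with $\abs I=n-1$ such that the hyperplane
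\[H=\cl_N(A'\cup I)\]
contains at least $\abs B/4^n$ elements of $B$. Choose $a_1\in A-H$ and $b_1\in J-I$. Then $b_1\notin H$.

The matroid $N'=(N|H)/I$ has $A'$ as a basis. The set $(B\cap H)-I$ is independent in $N'$ and has at least $m_{s-1}$ elements. By induction, we obtain a basis $F'$ of $N'$ and elements $a_2,\ldots,a_s$ and $b_2,\ldots,b_s$.

Now $F=F'\cup I\cup\{a_1\}$ is a basis of $N$, and its fundamental graph contains that of $F'$ as an induced subgraph. The set $F-\{a_1\}$ spans $H$. So $a_1$ is adjacent to $b_1$ and to none of $b_2,\ldots,b_s$.
\end{proof}

Let $\sigma\colon A\to B$ be a bijection between disjoint subsets of $E(M)$. We call $\sigma$ \emph{visible} if some fundamental graph of a minor of $M$ has an induced subgraph on $A\cup B$ in which the following holds: for all $a\in A$, among the neighbors of $\sigma(a)$, the element $a$ is the only one whose neighborhood is inclusion-wise minimal. One fixed MSO formula defines every visible bijection. Its parameters are $A$, $B$, the basis, and the contracted and deleted sets.

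\begin{lemma}\label{lem:order}
For all $n\ge2$ and $s\ge2$, there is $k$ with the following property. If $M$ has no $U_{n,2n}$-minor and $W$ is a well-linked set of size $k$, then there are distinct $u_0,\ldots,u_s\in W$ and visible bijections $\sigma$ and $\tau$ such that $\tau^{-1}\circ\sigma$ is the map $u_{i-1}\mapsto u_i$, for $1\le i\le s$.
\end{lemma}
\begin{proof}
Fix an arbitrary linear order $<$ on $W$. For each $2s$-element subset of $W$, consider the increasing bijection and the decreasing bijection from its first $s$ elements to its last $s$ elements. Color the subset according to which of these two are visible. By Ramsey's theorem, if $k$ is large, then $W$ has a subset $W'$ of any prescribed size whose $2s$-element subsets all have the same color.

We claim that in this color at least one of the two bijections is visible. Let $s'$ be large enough that every $4$-coloring of the edges of $K_{s'}$ has a monochromatic $K_s$. Choose $A,B\subseteq W'$ of size $m_{s'}$ such that every element of $A$ precedes every element of $B$. By Lemma~\ref{lem:count}, both are bases of a minor $N$. Apply Lemma~\ref{lem:triangular} to $N$, with $s'$ in place of $s$.

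Color each pair $i<j$ by the answers to two questions: whether $a_j$ is adjacent to $b_i$, and whether $a_i,a_j$ occur in the same order as $b_i,b_j$. Keep $s$ indices on which the color is constant. On these indices, the map $a_i\mapsto b_i$ is increasing or decreasing. The induced subgraph is either a perfect matching, or the half graph in which $a_j$ is adjacent to $b_i$ exactly when $j\ge i$. In both cases the map is visible. This proves the claim.

Now choose $u_0<\cdots<u_s<v_1<\cdots<v_s$ in $W'$. By the claim, there are visible bijections
\[
\sigma\colon\{u_0,\ldots,u_{s-1}\}\to\{v_1,\ldots,v_s\},\qquad
\tau\colon\{u_1,\ldots,u_s\}\to\{v_1,\ldots,v_s\}
\]
that are both increasing or both decreasing. Then $\sigma(u_{i-1})=\tau(u_i)$ for all $i$.
\end{proof}

\begin{restateB}
Let $n$ be a positive integer, and let $\cM$ be a class of matroids with no $U_{n,2n}$-minor. If $\cM$ has unbounded branch-width, then $\cM$ transduces all graphs, and its MSO theory is undecidable.
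\end{restateB}
\begin{proof}
We may assume that $n\ge2$. Let $G$ be a graph whose vertex set is contained in $\{1,\ldots,t\}$, where $t\ge2$, and let $s=t^2$. None of the formulas below depends on $G$.

By Theorem~\ref{thm:welllinked}, some $M\in\cM$ has a well-linked set to which Lemma~\ref{lem:order} applies. Thus a fixed formula with parameters defines the successor relation on $U=\{u_1,\ldots,u_s\}$. Transitive closure is expressible in MSO, so the order $u_1,\ldots,u_s$ is definable too.

Write $x_{ij}=u_{(i-1)t+j}$ for $1\le i,j\le t$. We call $i$ the \emph{row} and $j$ the \emph{column} of $x_{ij}$. With the parameter $\{x_{11},\ldots,x_{t1}\}$, we can express that two elements are in the same row. For $x\in U$, we can then define the set $P(x)$ of elements in its row up to and including $x$.

Two distinct elements $x,y\in U$ are in the same column exactly when they are in different rows and $\abs{P(x)}=\abs{P(y)}$. For elements in different rows, $P(x)$ and $P(y)$ are disjoint subsets of a well-linked set. So Lemma~\ref{lem:count} expresses this condition in MSO.

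Add the parameters $\{x_{ii}:i\in V(G)\}$ and $\{x_{ij}:ij\in E(G)\}$. The first is the vertex set of the graph to be defined. Two vertices $x$ and $y$ are adjacent if the second contains an element in the row of $x$ and the column of $y$. This graph is isomorphic to $G$. So $\cM$ transduces all graphs.

Given a first-order sentence $\varphi$ about graphs, we can compute an MSO sentence stating that, for some parameters, these formulas define a graph satisfying $\varphi$. It holds in a member of $\cM$ exactly when $\varphi$ holds in a finite graph. The latter problem is undecidable by Trakhtenbrot's theorem for graphs; see~\cite{EF}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
By Theorem~\ref{thm:seese}, we may assume that $\cM$ has bounded branch-width.

Both $M(T^+)$ and its dual have the $1$-subdivision of $T$ as a fundamental graph. So fixed formulas define $T$ in every matroid that has one of them as a minor. If $\cM$ has unbounded path-width, then by Theorem~\ref{thm:main} we obtain every tree in this way.

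Gollin, Hendrey, Mayhew, and Oum~\cite{GHMO} proved that, for every path $P$ and every $w$, each matroid of branch-width at most $w$ and sufficiently large branch-depth has the fan $M(P^+)$ as a minor. So if $\cM$ has unbounded branch-depth, then we obtain every path.
\end{proof}

Finally, we check that uniform minors must be excluded in Theorem~\ref{thm:seese} and Corollary~\ref{cor:three}. In $U_{n,2n}$ we have $\lambda(X)=\min\{\abs X,2n-\abs X\}$, so uniform matroids have unbounded branch-width. Every permutation of the ground set of a uniform matroid is an automorphism. A graph defined in one with $c$ set parameters is therefore a union of at most $2^c$ sets of pairwise twins, and so it is not a long path. Moreover, independence in $U_{r,m}$ is the condition $\abs X\le r$. The MSO theory of uniform matroids thus reduces to the theory of finite sets with Presburger arithmetic on their cardinalities, which is decidable~\cite{KNR}.

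\begin{thebibliography}{99}\small

\bibitem{AK} I.~Adler and M.~M. Kant\'e, Linear rank-width and linear clique-width of trees, \emph{Theoret. Comput. Sci.} 589 (2015).

\bibitem{BO} M.~Boja\'nczyk and P.~Ohlmann, Trees in graphs of large linear cliquewidth, arXiv:2501.17556.

\bibitem{CO} B.~Courcelle and S.~Oum, Vertex-minors, monadic second-order logic, and a conjecture by Seese, \emph{J. Combin. Theory Ser. B} 97 (2007).

\bibitem{DT} T.~N. Dang and R.~Thomas, Minors of two-connected graphs of large path-width, preprint, 2017.

\bibitem{DKO} M.~DeVos, O.~Kwon, and S.~Oum, Branch-depth: generalizing tree-depth of graphs, \emph{European J. Combin.} 90 (2020).

\bibitem{EF} H.-D. Ebbinghaus and J.~Flum, \emph{Finite Model Theory}, 2nd ed., Springer, 1999.

\bibitem{Forest} Excluding a forest vertex-minor, arXiv:2612.13111, 2026.

\bibitem{GGW} J.~Geelen, B.~Gerards, and G.~Whittle, Excluding a planar graph from $\mathrm{GF}(q)$-representable matroids, \emph{J. Combin. Theory Ser. B} 97 (2007).

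\bibitem{GK} J.~Geelen and K.~Kabell, The Erd\H{o}s--P\'osa property for matroid circuits, \emph{J. Combin. Theory Ser. B} 99 (2009).

\bibitem{GKMW} J.~Geelen, O.~Kwon, R.~McCarty, and P.~Wollan, The grid theorem for vertex-minors, \emph{J. Combin. Theory Ser. B} 158 (2023).

\bibitem{GHMO} J.~P. Gollin, K.~Hendrey, D.~Mayhew, and S.~Oum, Obstructions for bounded branch-depth in matroids, \emph{Adv. Comb.} (2021).

\bibitem{GJNW} C.~Groenland, G.~Joret, W.~Nadara, and B.~Walczak, Approximating pathwidth for graphs of small treewidth, \emph{ACM Trans. Algorithms} 19 (2023).

\bibitem{HS} P.~Hlin\v{e}n\'y and D.~Seese, Trees, grids, and MSO decidability: from graphs to matroids, \emph{Theoret. Comput. Sci.} 351 (2006).

\bibitem{HJMW} T.~Huynh, G.~Joret, P.~Micek, and D.~R. Wood, Seymour's conjecture on $2$-connected graphs of large pathwidth, \emph{Combinatorica} 40 (2020).

\bibitem{Kashyap} N.~Kashyap, Matroid pathwidth and code trellis complexity, \emph{SIAM J. Discrete Math.} 22 (2008).

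\bibitem{KR} F.~Klaedtke and H.~Rue{\ss}, Monadic second-order logics with cardinalities, \emph{Proc. ICALP} (2003).

\bibitem{KNR} V.~Kuncak, H.~H. Nguyen, and M.~Rinard, Deciding Boolean algebra with Presburger arithmetic, \emph{J. Automat. Reason.} 36 (2006).

\bibitem{KMOW} O.~Kwon, R.~McCarty, S.~Oum, and P.~Wollan, Obstructions for bounded shrub-depth and rank-depth, \emph{J. Combin. Theory Ser. B} 149 (2021).

\bibitem{KO} O.~Kwon and S.~Oum, Graphs of bounded depth-$2$ rank-brittleness, arXiv:1906.05753.

\bibitem{Oum} S.~Oum, Rank-width and vertex-minors, \emph{J. Combin. Theory Ser. B} 95 (2005).

\bibitem{OS} S.~Oum and P.~Seymour, Approximating clique-width and branch-width, \emph{J. Combin. Theory Ser. B} 96 (2006).

\bibitem{Oxley} J.~Oxley, \emph{Matroid Theory}, 2nd ed., Oxford University Press, 2011.

\bibitem{RS83} N.~Robertson and P.~Seymour, Graph minors. I. Excluding a forest, \emph{J. Combin. Theory Ser. B} 35 (1983).

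\bibitem{Seese} D.~Seese, The structure of the models of decidable monadic theories of graphs, \emph{Ann. Pure Appl. Logic} 53 (1991).

\end{thebibliography}
\end{document}
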